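# Singular instantons and knot traces: $s^\sharp=\nu^\sharp$ and $\widetilde s=\tau^\sharp$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the concordance invariants $s^\sharp,\widetilde s,\widetilde\varepsilon$ of singular instanton homology equal the invariants $\nu^\sharp,\tau^\sharp,\varepsilon^\sharp$ that Baldwin and Sivek defined by Dehn surgery. This was conjectured by Daemi, Imori, Sato, Scaduto and Taniguchi. More precisely, Gong's invariants $s^\sharp_\pm$ are the exact thresholds at which the framed instanton maps of knot traces vanish. This threshold theorem has a version over every field.

## 1. Introduction

### Previous results

Instanton Floer theory gives two families of concordance invariants of knots $K\subset S^3$.

The first uses connections that are singular along $K$. Kronheimer and Mrowka [KM4] defined $s^\sharp$ and proved $|s^\sharp|\le 2g_4$. Gong [Go] refined it as $s^\sharp=s^\sharp_++s^\sharp_-$. The main theorem of Daemi, Imori, Sato, Scaduto and Taniguchi [DISST, Theorem 1.1] gives a concordance homomorphism $\widetilde s$ to $\mathbb Z$ and an invariant $\widetilde\varepsilon\in\{-1,0,1\}$. They satisfy $\widetilde s\le g_4$, with equality for positive torus knots, and
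$$s^\sharp=2\widetilde s-\widetilde\varepsilon. \tag{1}$$

The second family uses connections that are not singular along $K$. Baldwin and Sivek [BS1, BS2] defined $\nu^\sharp(K)$ from the framed instanton homology of surgeries on $K$, and set
$$\tau^\sharp(K)=\tfrac12\lim_{n\to\infty}\frac{\nu^\sharp(\#^nK)}{n},\qquad \varepsilon^\sharp=2\tau^\sharp-\nu^\sharp .$$
Ghosh, Li and Wong [GLW] identified $\tau^\sharp$ with the tau invariant of sutured instanton homology. Li and Ye [LY2] extended $\nu^\sharp$ to an invariant $\nu^\sharp_{\mathbb F}$ for every field $\mathbb F$. Ghosh and Miller Eismeier [GME] independently treated $\mathbb F=\mathbb F_2$.

Conjecture 1.6 of [DISST] says that the two families agree. To my knowledge this was known only for classes of knots on which both sides can be computed. For example, $\widetilde s=\tau^\sharp$ on quasipositive and alternating knots, because all slice-torus invariants agree there.

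### New results

**Theorem A.** *For every knot $K\subset S^3$,*
$$s^\sharp(K)=\nu^\sharp(K),\qquad \widetilde s(K)=\tau^\sharp(K),\qquad \widetilde\varepsilon(K)=\varepsilon^\sharp(K).$$

This identifies every term of (1). It follows from a finer statement.

Let $X_n(K):S^3\to S^3_n(K)$ be the trace of $n$-surgery. The *parity* of a $U(2)$-bundle on $X_n(K)$ is the value modulo 2 of its first Chern class on a generator of $H_2(X_n(K))$. For $j\in\{0,1\}$, let $F^j_n(K)$ be the map on framed instanton homology induced by $X_n(K)$ with a bundle of parity $j$. Whether it vanishes depends on the bundle only through $j$.

**Theorem B.** *With rational coefficients, for every knot $K$ and every $n\in\mathbb Z$,*
$$F^0_n(K)\ne0\iff n\le 2s^\sharp_-(K),\qquad\quad F^1_n(K)\ne0\iff n\le 2s^\sharp_+(K)-2 .$$
*Over an arbitrary field $\mathbb F$, the same holds with $s^\sharp_-,s^\sharp_+$ replaced by the singular instanton invariants $s_0,s_1$ of Section 3, and $\nu^\sharp_{\mathbb F}=s_0+s_1$.*

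**Corollary C.** *For every knot $K\subset S^3$:*

1. *$s^\sharp(K)$ is odd or zero. If $\widetilde\varepsilon(K)=0$, then $\widetilde s(K)=0$.*
2. *$|s^\sharp(K)|\le\max(2g_4(K)-1,0)$. If $|\widetilde s(K)|=g_4(K)$, then $\widetilde\varepsilon(K)=\operatorname{sgn}\widetilde s(K)$.*
3. *If $s^\sharp(K)\neq0$, then $s^\sharp_\pm(K)=(s^\sharp(K)\pm1)/2$. Every non-slice quasipositive knot has $(s^\sharp_+,s^\sharp_-)=(g_4,g_4-1)$.*
4. *If $s^\sharp(K)=0$, then $(s^\sharp_+,s^\sharp_-)$ is $(0,0)$ when $\dim I^\sharp(S^3_0(K);\mathbb Q)>\dim I^\sharp(S^3_1(K);\mathbb Q)$, and is $(1,-1)$ otherwise.*
5. *If $\operatorname{char}\mathbb F\ne2$, then $|\nu^\sharp_{\mathbb F}(K)|\le 2g_4(K)$.*

Parts 1 and 2 answer parts (i) and (ii) of the question that ends [DISST, §4.3]. Part 3 removes the signature hypotheses from [DISST, Corollary 6.2]. The conjectured equality of these invariants with their Heegaard Floer counterparts is not addressed here.

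### Idea of the proof

Glue an immersed disk bounded by $K$ to the core of the handle in $X_n(K)$, and blow up the double points. The result is an embedded sphere, which we may take to have negative square. Its singular instanton invariant is a vector-valued Laurent polynomial.

A local calculation bounds the exponents in this polynomial and identifies its top coefficient with the non-singular map $F^j_n(K)$. The polynomial is also divisible by the polynomial that defines $s^\sharp_\pm(K)$. Comparing degrees gives one implication in Theorem B. Mirroring gives the other.

Relating one coefficient of a singular invariant to an ordinary Donaldson invariant is an idea of Kronheimer and Mrowka [KM1]. Divisibility arguments for immersed surfaces go back to Kronheimer [Kr]. Induction on the framing with the surgery triangle and the blow-up formula is used in [BS2, LY2]. A different relation between singular and surgery groups is Bhat's exact triangle [Bh].

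## 2. Background

Fix a field $\mathbb F$. Put
$$R=\mathbb F[u^{\pm1}]\subset\mathcal R=\mathbb F[t^{\pm1}],\qquad u=t^4 .$$
The symbol $\doteq$ means equality up to a unit. For $0\neq f\in R$, the *width* $w(f)$ is the largest exponent of $u$ in $f$ minus the smallest. Thus $w(fg)=w(f)+w(g)$. We write $U$ for the unknot and $\overline K$ for the reversed mirror of $K$.

We use the theory $I^\sharp$ of [KM2, KM3], defined by inserting a Hopf link at a base point. It can also be defined by a connected sum with $T^3$, as in [Sc, BS1]. Excision identifies the two versions ([KM3, §5], [LY1, §2.1]). The excision takes place near the base point, so it commutes with cobordism maps. Cobordisms carry a framed arc joining the base points and missing the singular surface. For handle attachments this is a product arc.

The following facts are known.

**(F1) Cobordism maps** [KM2, KM3, KM4]. Let $(W,S,c)$ be a connected cobordism, with $S$ an oriented properly embedded surface and $c$ the determinant of a $U(2)$-bundle. We call $c$ simply the bundle. In this paper each end is either a knot in $S^3$ or a 3-manifold with no knot.

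Along $S$, the trace-free curvature of a singular connection $A$ has the form $\operatorname{diag}(\Omega,-\Omega)$. Instantons are counted with weight $u^{\ell(A)}$, where
$$\ell(A)=-\frac{i}{2\pi}\int_S\Omega .$$
This number is additive under gluing. It depends only on the homotopy class of $A$ relative to its limits. For closed $S$ it lies in $\mathbb Z+\frac12c\cdot S-\frac14S\cdot S$.

For a knot $K\subset S^3$, a generator $a$ of the Floer complex contributes the module $u^{\mu(a)}R$, where $\mu(a)\in\mathbb R/\mathbb Z$ is its holonomy along the Seifert longitude. This gives the finitely generated $\mathbb Z/4$-graded $R$-module $I(K)=I^\sharp(K;\Gamma)$ of [KM4]. Put $I'(K)=I(K)/\text{torsion}$. An end $Y$ with no knot has the module $I^\sharp(Y,c;\mathbb F)\otimes R$.

After extending scalars to $\mathcal R$, a cobordism induces a map $I(W,S,c)$. These maps are defined, and respect composition, up to sign. If $S=\emptyset$, all weights are 1, and the map is the scalar extension of the usual $\mathbb F$-linear map $I^\sharp(W,c)$. Turning a cobordism upside down gives the dual map. Other conventions for the weights multiply the maps by units or replace $u$ by $u^{-1}$. Neither change affects the invariants below.

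**(F2) The unknot** ([KM3, §8], [KM4]). The critical set for $U$ is a nondegenerate 2-sphere. The module $I(U)$ is free on the point class $v_0$ and the fundamental class $v_1$, whose gradings differ by 2. In [KM4] these are $v_-$ and $v_+$. The standard disk $\emptyset\to U$ sends $1$ to $v_1$. The standard disk $U\to\emptyset$ sends $v_0$ to $1$ and $v_1$ to $0$. Duality pairs $v_0$ with $v_1$.

**(F3) Immersed surfaces** ([KM2, Proposition 5.2], [KM4, §3.1]). Let $S$ be a normally immersed oriented cobordism between knots in $[0,1]\times S^3$. Blow up its double points, take the proper transform, and use the trivial bundle. This defines a homogeneous $R$-linear map $\psi(S)$.

Up to a unit, a positive twist move or a finger move multiplies $\psi(S)$ by $1-u^2$, and a negative twist move leaves it unchanged. The map $h$ of the standard genus-one cobordism $U\to U$ satisfies $h^2\doteq4(u-1)^2$. These relations hold with integer coefficients, hence over $\mathbb F$.

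Two connected cobordisms $S,S'$ with the same ends and genus are homotopic relative to the boundary. They are therefore related by isotopies, these moves and their inverses. If they have $p$ and $p'$ positive double points, then on $I'$ we have
$$(1-u^2)^{p'}\psi(S)\doteq(1-u^2)^{p}\psi(S'). \tag{2}$$
We do not use the claim in [KM4] that $s^\sharp$ is Rasmussen's invariant, which was disproved in [Go].

**(F4) Ordinary blow-up** (see [LY2, §4]). The cobordism $([0,1]\times S^3)\#\overline{\mathbb{CP}}{}^2$, with no singular surface and a bundle that is even on the exceptional sphere, induces $\pm1$ on $I^\sharp(S^3)=\mathbb F$.

**(F5) Floer's exact triangle** ([Sc, §7.5]; see also [BS2, §3] and [LY2, §3]). Let $V_n:S^3_n(K)\to S^3_{n+1}(K)$ be given by a $(-1)$-framed handle on a meridian of $K$. Then
$$X_n(K)\cup V_n\cong X_{n+1}(K)\#\overline{\mathbb{CP}}{}^2 .$$
A generator of $H_2(X_n)$ corresponds to a generator of $H_2(X_{n+1})$ plus or minus the exceptional class.

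Every bundle $c$ on $X_n(K)$ has an extension over $V_n$, odd on the exceptional sphere, that gives an exact triangle
$$I^\sharp(S^3)\xrightarrow{I^\sharp(X_n,c)} I^\sharp(S^3_n(K),c)\xrightarrow{I^\sharp(V_n,c)} I^\sharp(S^3_{n+1}(K),c)\longrightarrow I^\sharp(S^3).$$
The third map is induced, for some bundle, by $X_{-n-1}(\overline K)$ turned upside down.

**(F6) Dimensions of surgeries** ([BS1, Theorem 1.1], [LY2, Theorem 1.1]). There is an integer $r_{\mathbb F}(K)$ such that
$$\dim I^\sharp(S^3_n(K);\mathbb F)=r_{\mathbb F}(K)+|n-\nu^\sharp_{\mathbb F}(K)|$$
for all integers $n\neq\nu^\sharp_{\mathbb F}(K)$. In characteristic zero, $\nu^\sharp_{\mathbb F}=\nu^\sharp$.

## 3. Gong's invariants as widths

Choose normally immersed annuli $A:U\to K$ and $A':K\to U$, with $p$ and $p'$ positive double points. By (2), both composites of $\psi(A)$ and $\psi(A')$ equal $(1-u^2)^{p+p'}$ on $I'$, up to units. So $I'(K)$ has a homogeneous basis $z_0,z_1$ with
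$$\psi(A)v_i=\sigma_iz_i,\qquad \psi(A')z_i=\sigma_i'v_i,\qquad \sigma_i\sigma_i'\doteq(1-u^2)^{p+p'}. \tag{3}$$
Define
$$s_i(K)=2p-w(\sigma_i)=w(\sigma'_i)-2p'\qquad(i=0,1).$$
The two expressions agree by (3). Hence $s_i(K)$ depends on neither annulus.

**Lemma 3.1.** $s_{1-i}(\overline K)=-s_i(K)$.

*Proof.* Turned upside down, $A'$ is an annulus $U\to\overline K$ with $p'$ positive double points. We have $I'(\overline K)=\operatorname{Hom}_R(I'(K),R)$, and this annulus induces the dual of $\psi(A')$. By (F2), it sends $v_{1-i}$ to $\sigma_i'$ times a homogeneous generator. Thus $s_{1-i}(\overline K)=2p'-w(\sigma_i')$. ∎

For $\mathbb F=\mathbb Q$, Gong's invariants are by definition [DISST, §4.2.2]
$$s^\sharp_-(K)=p-\operatorname{ord}_{u=1}\sigma_0,\qquad s^\sharp_+(K)=p-\operatorname{ord}_{u=1}\sigma_1 .$$

**Lemma 3.2.** *If $\operatorname{char}\mathbb F\neq2$, then $s_i(K)=p-\operatorname{ord}_{u=1}\sigma_i$. In particular, over $\mathbb Q$ we have $s_0=s^\sharp_-$ and $s_1=s^\sharp_+$.*

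*Proof.* Choose an embedded connected cobordism $\Sigma:U\to K$ of even genus $g$. By (2),
$$\psi(A)h^g\doteq(1-u^2)^p\psi(\Sigma). \tag{4}$$
Since $h^g\doteq(u-1)^g$, it follows that $(u+1)^p$ divides $\sigma_i$. The same argument shows that $(u+1)^{p'}$ divides $\sigma_i'$. By (3), $\sigma_i\doteq(u+1)^p(u-1)^a$ for some $a\ge 0$. Therefore $s_i=2p-(p+a)=p-a$. ∎

## 4. Two local computations

Let $E\subset\overline{\mathbb{CP}}{}^2$ be a projective line, so $E\cdot E=-1$. Form the connected sum of pairs
$$(P,C)=([0,1]\times S^3,[0,1]\times U)\ \#\ (\overline{\mathbb{CP}}{}^2,E).$$

**Lemma 4.1.** *If $c\cdot E\equiv e\pmod 2$, then $I(P,C,c)\,v_i=\pm t^{(-1)^e}v_i$ for $i=0,1$.*

*Proof.* This is the usual count of minimal reducibles, as in the proof of the twist formula in [Kr, KM2] and in [DS, §2].

On the closed pair $(\overline{\mathbb{CP}}{}^2,E)$, a singular connection of energy $\kappa$ has index
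$$8\kappa-\tfrac32(\chi+\sigma)(\overline{\mathbb{CP}}{}^2)+\tfrac12E\cdot E+\chi(E)=8\kappa-\tfrac32 .$$
Reducible instantons correspond to line bundles $L$. The trace-free curvature of such an instanton represents
$$c_1(L)+\tfrac14[E]-\tfrac12c=x[E],\qquad x\in\tfrac14-\tfrac e2+\mathbb Z .$$
It has $\kappa=x^2$ and $\ell=x$. So there is a unique reducible $A_0$ of least energy. It has $x=(-1)^e/4$, index $-1$ and stabilizer $S^1$.

All energies lie in $\frac1{16}+\frac12\mathbb Z$. Hence every instanton on the closed pair has index at least $-1$. After a small generic perturbation, as in [DS, §2], $A_0$ is unobstructed and is the only solution of index $-1$.

Now stretch the connected sum neck, whose cross-section is $(S^3,U)$. A sequence of index-zero solutions has a subsequence converging to a possibly broken trajectory $A_1$ on the product and a solution $A_2$ on the closed pair. The flat connection on the neck has stabilizer $S^1$, so
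$$0\ \ge\ \operatorname{ind}A_1+\operatorname{ind}A_2+1 .$$
The inequality is strict if energy is lost in bubbles or on the neck.

Since $\operatorname{ind}A_1\ge0$ and $\operatorname{ind}A_2\ge-1$, no energy is lost, $A_1$ is constant, and $A_2=A_0$. Conversely, each constant trajectory glues to $A_0$ to give exactly one regular solution, because the stabilizer of $A_0$ acts transitively on the circle of gluing parameters. The weight of this solution is $u^{\ell(A_0)}=t^{(-1)^e}$. ∎

Let $D\subset X_n(K)$ be the core disk, extended to the incoming end. Then $(X_n(K),D)$ is a cobordism from $(S^3,K)$ to $(S^3_n(K),\emptyset)$.

**Lemma 4.2.** *Let $c$ be a bundle of odd parity on $X_{-2}(U)$. For $i=0,1$, the element $I(X_{-2}(U),D,c)\,v_i$ is nonzero and constant in $t$.*

*Proof.* Let $N$ be the disk bundle over $S^2$ of Euler number $-2$. Then $X_{-2}(U)$ is $N$ minus a small ball centred on the zero section, and $D$ is the rest of the zero section. Tensoring with a line bundle changes neither moduli spaces nor weights. So we may take $c$ dual to a fibre $f$ that misses the ball.

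*Flat connections.* The Hopf link at the base point carries a single flat connection, which is irreducible and nondegenerate. Flat connections in the $I^\sharp$ theory are therefore homomorphisms, not taken up to conjugacy,
$$\rho:\pi_1\big(X_{-2}(U)\setminus(D\cup f)\big)\to SU(2)$$
that are traceless on meridians of $D$ and equal $-1$ on meridians of $f$.

This fundamental group is infinite cyclic, generated by a meridian $\gamma$ of $D$. A meridian of $f$ is $\gamma^{\pm2}$. The corresponding groups at both ends map isomorphically to it. In $SU(2)$, the conditions $\operatorname{tr}\rho(\gamma)=0$ and $\rho(\gamma)^2=-1$ are equivalent. So the space $M$ of flat connections and the critical sets $C_\pm$ at the two ends are 2-spheres, and both restriction maps $M\to C_\pm$ are diffeomorphisms.

*Regularity.* The adjoint bundle of $\rho$ becomes trivial on the double cover branched along $D$. This cover is a punctured disk bundle of Euler number $-1$. It has $b_1=b^+=0$, and its ends are 3-spheres. Hence, before the Hopf link is inserted, the twisted $H^1$ vanishes on the ends, and the twisted $H^1$ and $H^+$ vanish on the cobordism. By Mayer–Vietoris, inserting the Hopf link adds only the two conjugation directions to $H^1$. Thus $C_\pm$ are Morse–Bott and $M$ is regular.

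*The count.* Choose small perturbations at the ends that restrict to Morse functions with two critical points on $C_\pm$. A solution from $a\in C_-$ to $b\in C_+$ has index
$$8\kappa+\operatorname{ind}(a)-\operatorname{ind}(b).$$
Here $\kappa\in\frac12\mathbb Z$ is the energy of its homotopy class before perturbation, and the Morse indices are 0 or 2. Index zero forces $\kappa=0$. By compactness, the solutions being counted then lie close to $M$.

Since $M$ is regular, Morse–Bott gluing identifies their count with the map $H_*(C_-)\to H_*(C_+)$ defined by the correspondence $C_-\leftarrow M\to C_+$. This is the same argument that computes the disk maps in (F2). The correspondence is the graph of a diffeomorphism, so the map is an isomorphism. Flat connections have $\ell=0$, so no nonzero power of $t$ occurs. Finally, the Floer complexes at both ends have zero differential, by parity. ∎

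## 5. Spheres of negative square

For $m\ge1$ and a bundle $c$ on $X_{-m}(U)$, put $L_m=S^3_{-m}(U)$ and
$$Z_i(m,c)=I(X_{-m}(U),D,c)\,v_i\ \in\ I^\sharp(L_m,c)\otimes\mathbb F[t^{\pm1}],$$
$$\phi(m,c)=I^\sharp(X_{-m}(U),c)(1)\ \in\ I^\sharp(L_m,c).$$
The first counts instantons singular along $D$. The second counts instantons with no singularity along $D$. The next proposition is the key step.

**Proposition 5.1.** *Let $c$ have parity $j\in\{0,1\}$.*

*(a) For $i=0,1$, only powers $t^k$ with $|k|\le m-2i$ occur in $Z_i(m,c)$.*

*(b) If $m\ge1+j$, then $\phi(m,c)\neq0$, and the coefficient of $t^{m-2j}$ in $Z_j(m,c)$ is a nonzero multiple of $\phi(m,c)$.*

*Proof.* We use induction on $m$, for all bundles at once.

*The case $m=1$.* The pair $(X_{-1}(U),D)$ is $(P,C)$ followed by the standard disk $U\to\emptyset$. By Lemma 4.1 and (F2),
$$Z_0(1,c)=\pm t^{(-1)^j},\qquad Z_1(1,c)=0 .$$
If $j=0$, then $\phi(1,c)=\pm1$ by (F4). This proves (a) and (b) for $m=1$.

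*The recursion.* Let $m\ge2$, and consider $X_{-m}(U)\cup V_{-m}$. Attach its two handles in the opposite order. The $(-1)$-framed handle on the meridian, together with $[0,1]\times U$, gives the pair $(P,C)$. The handle on $U$ then has framing $-m+1$. So
$$(X_{-m}(U),D)\cup(V_{-m},\emptyset)\ \cong\ (P,C)\cup(X_{-m+1}(U),D). \tag{5}$$

For $e=0,1$, extend $c$ over $V_{-m}$ so that it has parity $e$ on $P$. Both choices are possible, since a generator of $H_2(X_{-m}(U))$ and the exceptional class form a basis of the second homology of the union. For $e=1$, use the extension in (F5).

Let $G_e$ be the resulting $\mathbb F$-linear map of $V_{-m}$. Let $c_e$ be the resulting bundle on $X_{-m+1}(U)$, which has parity $j+e$ modulo 2. By (5) and Lemma 4.1,
$$G_0Z_i(m,c)=\pm t\,Z_i(m-1,c_0),\qquad G_1Z_i(m,c)=\pm t^{-1}Z_i(m-1,c_1). \tag{6}$$
Forget the surfaces in (5) and apply (F4). Together with (F5), this gives
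$$G_0\,\phi(m,c)=\pm\phi(m-1,c_0),\qquad \ker G_1=\mathbb F\cdot\phi(m,c). \tag{7}$$

*The case $(m,j)=(2,1)$.* By Lemma 4.2, both $Z_i(2,c)$ are nonzero constants. This gives (a). Since $Z_1(1,c_1)=0$, equation (6) gives $G_1Z_1(2,c)=0$. By (7), the nonzero vector $Z_1(2,c)$ is a multiple of $\phi(2,c)$. This gives (b).

*The remaining cases.* Now $m-1\ge1+j$, so $\phi(m-1,c_0)\ne0$ by induction. By (7), $\phi(m,c)\neq0$ and
$$\ker G_0\cap\ker G_1=0 .$$
If $|k|>m-2i$, then (6) and the inductive statement (a) show that both $G_0$ and $G_1$ kill the coefficient of $t^k$ in $Z_i(m,c)$. That coefficient is therefore zero, which proves (a).

Let $y$ be the coefficient of $t^{m-2j}$ in $Z_j(m,c)$. Up to sign, $G_1y$ is the coefficient of $t^{m-2j+1}$ in $Z_j(m-1,c_1)$. This is zero by (a), so $y$ is a multiple of $\phi(m,c)$. Up to sign, $G_0y$ is the coefficient of $t^{m-1-2j}$ in $Z_j(m-1,c_0)$. This is nonzero by the inductive statement (b). So $y\ne0$, which proves (b). ∎

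## 6. Proofs of Theorems A and B

**Proposition 6.1.** *If $F^j_n(K)\neq0$, then $n\le 2s_j(K)-2j$.*

*Proof.* Choose a normally immersed annulus $A:U\to K$ with $p$ positive double points. After positive twist moves, we may assume that
$$m:=4p-n\ge2 .$$
Let $(W_A,\overline A)$ be the blow-up of $([0,1]\times S^3,A)$ at all the double points. Set
$$(W,\Delta)=(W_A,\overline A)\cup(X_n(K),D).$$
Then $\Delta$ is an embedded disk bounded by the incoming unknot. Give $W$ a bundle $c$ that is trivial on $W_A$ and has parity $j$ on $X_n(K)$.

Cap off $\Delta$ with a standard disk. The homology class of the resulting sphere is a generator of $H_2(X_n(K))$, plus $\pm2$ times the exceptional class at each positive double point. Negative double points contribute zero. So the sphere has square $n-4p=-m$, and $c$ has parity $j$ on it.

A thin regular neighbourhood of the union of $\Delta$ and the incoming end is therefore $X_{-m}(U)$, with core disk $\Delta$. We take it thin enough to meet the base arc only in an initial product segment. This gives a second decomposition
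$$(W,\Delta)=(X_{-m}(U),D)\cup(Q,\emptyset),\qquad Q:L_m\to S^3_n(K).$$

Compute $I(W,\Delta,c)v_j$ using both decompositions. The target is a free module, so torsion in $I(K)$ contributes nothing. By (3),
$$\sigma_j\cdot I(X_n(K),D,c)\,z_j\ \doteq\ I^\sharp(Q,c)\,Z_j(m,c). \tag{8}$$

The map $I^\sharp(Q,c)$ is constant in $t$. By Proposition 5.1(a), the right side of (8) involves only powers $t^k$ with $|k|\le m-2j$. By Proposition 5.1(b), its coefficient of $t^{m-2j}$ is a nonzero multiple of
$$I^\sharp(Q,c)\,\phi(m,c)=\pm I^\sharp(W,c)(1)=\pm F^j_n(K)(1).$$
The last equality is (F4). This vector is nonzero by hypothesis.

Choose a basis of $I^\sharp(S^3_n(K),c)$. Some coordinate of the right side of (8) is then a nonzero Laurent polynomial in $t$, with exponents in an interval of length $2(m-2j)$. It is divisible by $\sigma_j(t^4)$, whose extreme exponents differ by $4w(\sigma_j)$. Therefore
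$$4w(\sigma_j)\le2(4p-n-2j).$$
Since $s_j(K)=2p-w(\sigma_j)$, this is the claimed inequality. ∎

**Lemma 6.2.** *Exactly one of $F^j_n(K)$ and $F^{1-j}_{-n-1}(\overline K)$ is nonzero.*

*Proof.* The statement is symmetric under $(K,n,j)\mapsto(\overline K,-n-1,1-j)$. So we may assume that $n$ is odd.

Apply (F5) with a bundle of parity $j$. Since $I^\sharp(S^3)$ is one-dimensional, exactly one of the first and third maps is nonzero. The third map is dual to $F^{j'}_{-n-1}(\overline K)$ for some $j'$. It remains to find $j'$.

For even $k$, restriction $H^2(X_k;\mathbb Z/2)\to H^2(S^3_k;\mathbb Z/2)$ is an isomorphism. So for even framings the parity of a bundle can be read off on the boundary. The bundle on $S^3_{n+1}(K)$ is the restriction of a bundle of parity $1-j$ on $X_{n+1}(K)$, because the extension in (F5) is odd on the exceptional sphere. Since $n+1$ is even, $j'=1-j$. ∎

*Proof of Theorem B.* Proposition 6.1 gives one implication. For the other, suppose $n\le2s_j(K)-2j$. By Lemma 3.1,
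$$-n-1\ \ge\ -2s_j(K)+2j-1\ >\ 2s_{1-j}(\overline K)-2(1-j).$$
Proposition 6.1, applied to $\overline K$, gives $F^{1-j}_{-n-1}(\overline K)=0$. By Lemma 6.2, $F^j_n(K)\ne0$. We have proved, over every field,
$$F^j_n(K)\neq0\iff n\le2s_j(K)-2j. \tag{9}$$
Lemma 3.2 turns this into the stated result over $\mathbb Q$.

Next put $d_n=\dim I^\sharp(S^3_n(K);\mathbb F)$. Apply (F5) with parity $j\equiv n\pmod 2$. The bundles on $S^3_n(K)$ and $S^3_{n+1}(K)$ are then both trivial modulo 2. Hence
$$d_{n+1}-d_n=\begin{cases}-1&\text{if }F^j_n(K)\ne0,\\ +1&\text{if }F^j_n(K)=0.\end{cases} \tag{10}$$
Take $M$ large, and let $n$ range over $-2M\le n\le2M-1$. By (9), the first case of (10) occurs for the $M+s_0+1$ even values $n\le 2s_0$ and for the $M+s_1-1$ odd values $n\le 2s_1-3$. Summing (10) gives
$$d_{2M}-d_{-2M}=4M-2(2M+s_0+s_1)=-2(s_0+s_1).$$
By (F6), the left side is $-2\nu^\sharp_{\mathbb F}(K)$. Therefore $\nu^\sharp_{\mathbb F}=s_0+s_1$. ∎

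*Proof of Theorem A.* Over $\mathbb Q$, Theorem B gives $\nu^\sharp=s^\sharp_-+s^\sharp_+=s^\sharp$. Since $\widetilde s$ is additive and $\widetilde\varepsilon$ is bounded, (1) gives
$$\widetilde s(K)=\tfrac12\lim_{n\to\infty}\frac{s^\sharp(\#^nK)}n=\tfrac12\lim_{n\to\infty}\frac{\nu^\sharp(\#^nK)}n=\tau^\sharp(K).$$
Finally, $\widetilde\varepsilon=2\widetilde s-s^\sharp=2\tau^\sharp-\nu^\sharp=\varepsilon^\sharp$. ∎

## 7. Proof of Corollary C

1. The invariant $\nu^\sharp$ is always odd or zero [BS2, Theorem 1.2], so the same holds for $s^\sharp$. If $\widetilde\varepsilon=0$, then $s^\sharp=2\widetilde s$ is even, and hence zero.

2. The inequality holds for $\nu^\sharp$ [BS1, §1.1], hence for $s^\sharp$. If $\widetilde s=g_4>0$, it gives $\widetilde\varepsilon=2g_4-s^\sharp\ge1$, so $\widetilde\varepsilon=1$. The case $\widetilde s=-g_4<0$ is symmetric. If $g_4=0$, all the invariants vanish.

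3. We have $0\le s^\sharp_+-s^\sharp_-\le2$ [DISST, §4.2.1]. If $s^\sharp\ne0$, then $s^\sharp$ is odd by part 1, so this difference is 1. A non-slice quasipositive knot has $\widetilde s=g_4>0$ [DISST, Corollary 1.2]. It therefore has $s^\sharp=2g_4-1$ by part 2.

4. If $s^\sharp=0$, the same inequality leaves only $(0,0)$ and $(1,-1)$. By (9), the first occurs exactly when $F^0_0(K)\neq0$. By (10), this is equivalent to $d_0>d_1$.

5. Equation (4) holds for an embedded connected cobordism of any genus, so take $g=g_4(K)$. Since $h^2\doteq(u-1)^2$, we have $w(\det h)=2$. Taking determinants in (4) gives $w(\sigma_0)+w(\sigma_1)+2g\ge4p$. Thus $\nu^\sharp_{\mathbb F}=s_0+s_1\le2g$. Applying this to $\overline K$ and using Lemma 3.1 gives the lower bound. ∎
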